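\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\D}{\mathsf D}
\newcommand{\sP}{\mathsf P}
\newcommand{\sC}{\mathsf C}
\newcommand{\eps}{\epsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Ising interface under Kawasaki dynamic]{Ising interface under the Kawasaki dynamic\\ and linearized stochastic Mullins--Sekerka equation}
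\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the nearest-neighbour Kawasaki dynamic for the Ising model on $\Z^2$ at a fixed low temperature, started from equilibrium with one horizontal interface. We show that, on lengths of order $N$ and times of order $N^3$, the fluctuations of the interface converge in law to the solution of the linearized stochastic Mullins--Sekerka equation. The coefficient of this equation is given by the Green--Kubo conductivity of the pure phases. In particular, the height above a given point converges to a fractional Brownian motion of index $1/6$.
\end{abstract}

\maketitle
\tableofcontents

\section{Model and main results}

\subsection{Conservative dynamic of a phase boundary}
Fix an inverse temperature $\beta$, and give $\sigma\in\{-1,1\}^{\Z^2}$ the formal energy $H(\sigma)=-\sum_{v\sim v'}\sigma_v\sigma_{v'}$. Write $\sigma^v$ for the configuration with the spin at $v$ reversed, and $\sigma^e$ for the one where the spins at the ends of the edge $e$ are exchanged. The \emph{Kawasaki dynamic} is the Markov process $(\sigma_t)_{t\ge0}$ with generator $\mathcal L=-\sum_e\nabla_e$, where
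\begin{equation}
\nabla_eG(\sigma):=c_e(\sigma)\big(G(\sigma)-G(\sigma^e)\big),\qquad c_e(\sigma):=\big(1+e^{\beta(H(\sigma^e)-H(\sigma))}\big)^{-1}.
\end{equation}
We are interested in configurations with the plus phase at the bottom and the minus phase at the top. For $x\in\Z$, define $\Sigma_x$, up to a constant, by $\Sigma_x(y)-\Sigma_x(y-1)=\sigma_{(x,y)}$. The \emph{height} $h(x)$ is the largest maximizer of $\Sigma_x$.

No Gibbs probability measure on $\Z^2$ carries an interface \cite{Aiz,Hig}. An interface at equilibrium is instead described from one of its points, as in \cite{Gal,BLP}. For large $\beta$ this gives a translation invariant, $\sigma$-finite measure $\nu$, which satisfies the DLR equations and under which there is exactly one infinite contour. We give its construction in Section \ref{sec:prelim}. The restriction $\mu$ of $\nu$ to $\{h(0)=0\}$ is a probability measure. Under $\mu$, the function $N^{-1/2}h(N\cdot)$ converges to a two-sided Brownian motion with some variance $\chi>0$. We start the dynamic from $\mu$, write $h_t$ for the height of $\sigma_t$, and set
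\begin{equation}
u^N_t(x):=N^{-1/2}\,h_{N^3t}(Nx),\qquad (N^3t,Nx)\in\N\times\Z .
\end{equation}
Bilinear interpolation makes $u^N$ a random element of $C([0,\infty)\times\R)$, with the local uniform topology.

Since the magnetization is conserved, the interface can move only if matter is carried through the two phases. The classical prediction is the Mullins--Sekerka law \cite{MS,LT}, under which a wave with wave number $\zeta$ relaxes at a rate proportional to $|\zeta|^3$. Its formal derivation from lattice models is discussed by Spohn \cite{Spohn}. We prove this prediction for the equilibrium fluctuations. There are three obstacles: the dynamic is not monotone, it is not of gradient type, and the system sits at phase coexistence, where the diffusive spectral gap behind the usual non-gradient method fails \cite{CCM}.

We now review earlier work. The Brownian limit of the static interface is classical, and holds up to the critical temperature \cite{GI}. For non-gradient lattice gases, hydrodynamics is known under mixing conditions \cite{VY} and equilibrium fluctuations are known for product measures \cite{Fun}; these results concern a single phase. The Mullins--Sekerka flow has been derived from the deterministic Cahn--Hilliard equation \cite{ABC}, and a stochastic Cahn--Hilliard equation is obtained from a one-dimensional model with Kac interaction in \cite{Zha}. For dynamics that do not conserve the magnetization, we mention motion by curvature at zero temperature \cite{LST}, polynomial mixing at low temperature \cite{GG}, and interface fluctuations under fast stirring \cite{FLS}. We know of no earlier scaling limit for the moving interface of a short-range Ising model with conservative dynamic at fixed positive temperature.

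\subsection{Stochastic PDE with a nonlocal drift}
Let $\pi^\pm$ be the pure phases, $m_*:=\pi^+(\sigma_0)$, and let $\tau_v$ denote translation by $v$. Consider the formal sums $M_i:=\frac12\sum_vv_i\sigma_v$, $i=1,2$, and $\mathbf f:=\sum_v\tau_vf$ for a local function $f$. For such a sum $G$, the pair $\nabla G:=(\nabla_{\{0,e_1\}}G,\nabla_{\{0,e_2\}}G)$ is a well-defined element of $\mathbb H:=L^2(\pi^+)^2$. The Green--Kubo \emph{conductivity}, in its variational form, and the constant $\kappa$ are
\begin{equation}\label{eq:GK}
\varsigma:=\inf_{f\text{ local}}\|\nabla(M_1+\mathbf f)\|_{\mathbb H}^2,\qquad \kappa:=\frac{2\varsigma}{m_*^2}.
\end{equation}
Let $\xi$ be a space-time white noise. The limiting equation is
\begin{equation}\label{eq:SPDE}
\partial_tu=-\cA u+\sqrt{2\kappa}\,|\partial_x|^{1/2}\xi,\qquad \cA:=\frac\kappa\chi|\partial_x|^3 .
\end{equation}
Its initial condition $u_0$ is a two-sided Brownian motion of variance $\chi$, with $u_0(0)=0$, independent of $\xi$. By its solution we mean the continuous Gaussian field
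\[
u_t=e^{-t\cA}u_0+\sqrt{2\kappa}\int_0^te^{-(t-s)\cA}|\partial_x|^{1/2}\xi(ds).
\]
The first term makes sense because the kernel of $e^{-t\cA}$ is $O(|x|^{-4})$. We write $|\varphi|_s^2:=\frac1{2\pi}\int|\zeta|^{2s}|\hat\varphi(\zeta)|^2d\zeta$, and $\langle\cdot,\cdot\rangle_s$ for the corresponding inner product. Test functions belong to $C_c^\infty(\R)$. If $\int\varphi=0$, then $u_t(\varphi):=\int\varphi u_t$ has variance $\chi|\varphi|_{-1}^2$.

\subsection{From the conservation law to a harmonic observable}
The discrete counterpart of $u_t(\varphi)$ is
\begin{equation}
X_N(\varphi):=N^{-3/2}\sum_x\varphi(x/N)\big(h(x)-h(0)\big).
\end{equation}
The quadratic variation of this observable is of order one already at time $N^2$, so it does not reveal the correct time scale. Extend instead $\varphi$ to a function $\Phi$ on $\R^2$, even in the vertical variable, and consider
\[
\frac12\sum_v\Phi(v/N)\sigma_v .
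\]
The fluctuations of this sum are dominated by those of the interface, so it is close to $m_*N^{3/2}X_N(\varphi)$. On the other hand, an exchange modifies it by only $O(1/N)$, and its quadratic variation grows at a rate of order $\int|\nabla\Phi|^2$. This explains the time scale $N^3$. The best choice of $\Phi$ is the harmonic extension, whose energy $2|\varphi|_{1/2}^2$ accounts for the noise in \eqref{eq:SPDE}. We have no direct control of the drift of this observable on the time scale $N^3$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
There exists $\beta_0<\infty$ such that for every $\beta\ge\beta_0$ we have $0<\varsigma<\infty$, and
\[
u^N\xrightarrow[N\to\infty]{\text{law}}u\qquad\text{in }C([0,\infty)\times\R),
\]
where $u$ is the solution of \eqref{eq:SPDE}.
\end{theorem}

\begin{corollary}\label{cor:main}
For $\beta\ge\beta_0$, the process $(u^N_t(0))_{t\ge0}$ converges in law to a fractional Brownian motion of index $1/6$, and
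\[
\lim_{t\to\infty}t^{-1/3}\,\mathbb E\big[h_t(0)^2\big]=\frac2\pi\,\Gamma(2/3)\,\chi^{2/3}\kappa^{1/3}.
\]
\end{corollary}

Our starting point is the method used by Faug\`ere and Labb\'e \cite{FL}, after \cite{EL}, for an interface above a wall in infinite volume. The Lyons--Zheng decomposition \cite{LZ} removes a drift that cannot be estimated, and the resulting bound on time increments is interpolated with static regularity. Applied to the observables above, this gives tightness. It also gives a sharp upper bound on the noise of any limit point.

It remains to prove a matching lower bound on the Dirichlet form. To a function $G$ we attach a random \emph{chemical potential}, which is its derivative when one minus spin is turned into a plus. We show that the trace of this field on the interface obeys the Gibbs--Thomson condition, and that its gradient costs the energy $\varsigma$ in the bulk. Neither step uses a spectral gap. Several ingredients are adapted from earlier work: the renewal structure of contours \cite{Gal,DKS,IST}, the comparison of two copies along their disagreements \cite{vdB}, canonical paths \cite{DS}, the moving particle argument of \cite{SY}, and Varadhan's localization by conditional expectations \cite{Var,VY}. The proof is restricted to large $\beta$, to a horizontal interface and to equilibrium.

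\subsection*{Conventions}
We write $\|\cdot\|_p$ for the $L^p$ norm of the underlying probability measure, and $E_\Lambda$ for the conditional expectation given the spins in $\Lambda$. A quantity is \emph{negligible} if it is $O(N^{-q})$ for every $q$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We set
\[
k:=\lceil N^\eps\rceil,\qquad b:=\lceil N^{3/4}\rceil .
\]
The implicit constants in $N^{O(\eps)}$ are absolute, and $\eps>0$ is fixed so small that all these factors are $O(N^{1/100})$. Then $\beta_0$ is chosen large. Other constants may depend on $\beta$ and on test functions.

\section{Preliminaries: contours and invariant measure}\label{sec:prelim}

\subsection{Bubbles}
Let $\omega=\omega(\sigma)$ be the set of dual edges separating opposite spins. Two edge sets \emph{meet} if they share a vertex. The finite connected components of $\omega$ are called \emph{bubbles}. For a set $D$ of dual vertices, let $P_D$ be the gas of pairwise non-meeting bubbles that avoid $D$, each edge having weight $e^{-2\beta}$.

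We use the cluster expansion \cite{KP} in the following form. For large $\beta$ there is a function $\Xi$ of finite connected edge sets, invariant under the lattice symmetries, with $|\Xi(\sC)|\le e^{-3\beta|\sC|/2}$, such that the logarithm of the partition function in a finite vertex set $V$ equals $\sum_{\sC\subset V}\Xi(\sC)$. In particular $P_D$ exists as a thermodynamic limit, and $P_\emptyset$ is the law of the contours under $\pi^\pm$.

Let $S$ be a finite edge set. Summing over the bubbles that cover $S$, the Peierls argument gives $P_D(S\subset\cB)\le(2e^{-\beta})^{|S|}$. Hence two samples $\cB,\cB'$ of such gases, however they are coupled, satisfy
\begin{equation}\label{eq:Peierls}
\mathbb P(S\subset\cB\cup\cB')\le\vartheta^{|S|},\qquad \vartheta:=2(2e^{-\beta})^{1/2}.
\end{equation}

\begin{lemma}[Coupling]\label{lem:coupling}
Let $\cB\sim P_D$ and $\cB'\sim P_{D'}$ be independent. Let $\cK$ be the union of the components of $\cB\cup\cB'$ that contain a vertex of $D\triangle D'$. Then $(\cB\setminus\cK)\cup(\cB'\cap\cK)$ has law $P_{D'}$.
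\end{lemma}

\begin{proof}
In finite volume, exchanging between the two samples all bubbles outside $\cK$ is an involution which preserves weights. By \eqref{eq:Peierls} the components have exponential tails uniformly in the volume, so we may pass to the limit.
\end{proof}

Consequently, modifying $D$ at distance at least $r$ from a finite set $\Lambda$ changes the law of the bubbles surrounding the sites of $\Lambda$ by at most $C|\Lambda|e^{-cr}$ in total variation. Conditioning on the bubbles that meet a region amounts to enlarging $D$. Thus distant regions are independent up to errors of the same form.

\subsection{The interface state}
A \emph{decorated interface} consists of an infinite connected set $\gamma$ of dual edges, with even degrees, and of a family of finite connected edge sets meeting $\gamma$, called decorations. We call $x\in\Z$ a \emph{break} if the line $\{x\}\times\R$ is crossed by exactly one edge of $\gamma$ and by no decoration. What lies between two consecutive breaks, up to translation, is a \emph{piece}.

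A piece $a$ has a length $\ell(a)\ge1$, a rise $y(a)\in\Z$, a graph $\gamma_a$ (the part of $\gamma$ strictly between the two lines), and decorations $\sC$. Its \emph{excess} is $\|a\|:=|\gamma_a|+1-\ell(a)+\sum|\sC|$. Each inner line is crossed by an additional edge, so $\ell(a)-1\le\|a\|$ and $|\gamma_a|\le2\|a\|$. Hence at most $C_0^n$ pieces have excess $n$, for an absolute constant $C_0$.

Write $V(\cdot)$ for vertex sets. Let $c_\beta$ be the sum of $|\Xi(\sC)|$ over all $\sC$ containing a given vertex, and put
\begin{align*}
\phi(\sC,\gamma)&:=\exp\big(|\Xi(\sC)|\,|V(\sC)\cap V(\gamma)|-\Xi(\sC)1\{\sC\text{ meets }\gamma\}\big)-1\in[0,e^{-\beta|\sC|}],\\
\mathsf w(a)&:=e^{-2\beta(|\gamma_a|+1-\ell(a))-c_\beta(|V(\gamma_a)|-\ell(a))}\prod_{\sC}\phi(\sC,\gamma_a)\le e^{-\beta\|a\|}.
\end{align*}
The flat piece of length one has weight $1$. So there is $t_\beta>0$ such that $\mathsf w(a)e^{-t_\beta\ell(a)}$ is a probability distribution. For large $\beta$ it satisfies
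\begin{equation}\label{eq:piece}
\mathbb E\,e^{\beta\|a\|/2}\le2 .
\end{equation}
By symmetry $\mathbb E\,y=0$. We set $\bar\ell:=\mathbb E\,\ell$ and $\chi:=\mathbb E\,y^2/\bar\ell>0$.

Concatenate independent pieces into a stationary two-sided renewal sequence, and anchor the first nonnegative break at height zero. Given the pieces, sample the bubbles from $P_{V(\gamma)}$. Let $\sigma$ have these contours, with the plus phase below $\gamma$. We define $\nu$ as the sum of all vertical translates of the law of $\sigma$.

\begin{proposition}\label{prop:DLR}
The measure $\nu$ is translation invariant and satisfies the DLR equations, that is, $\nu(d\sigma^v)=e^{-\beta(H(\sigma^v)-H(\sigma))}\nu(d\sigma)$ for all $v$.
\end{proposition}

The proof is in Appendix \ref{app:DLR}. We call \emph{invariant} a function that is unchanged by vertical translations, and identify functions on the support of $\mu$ with invariant functions. The law of an invariant function is the same whether we anchor a break or pin $h(x)=0$, for any $x$. Since $h(x)$ depends only on the column $x$, pinning it preserves the DLR equations outside that column.

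\subsection{Estimates under the invariant measure}
Set
\[
\rho(x):=1+\max\{|y-h(x)|:\Sigma_x(y)\ge\Sigma_x(h(x))-2\}.
\]
An exchange moves $h(x)$ by at most $\rho(x)$, and only the edges within distance $\rho(x)+2$ of $(x,h(x))$ can move it. The \emph{window} $\cW_x$ is the $\sigma$-field generated by the spins at $(x+x',h(x-k-1)+y')$, for $|x'|,|y'|\le k$.

\begin{lemma}\label{lem:static}
\begin{enumerate}[(i)]
\item Under $\mu$, the variable $\rho(x)$, the excess of the piece covering $x$, and the distance from $(x,h(x))$ to the farthest point of $\gamma$ on the line $\{x\}\times\R$ have exponential tails. Moreover $\|h(x)-h(x')\|_p\le C_p|x-x'|^{1/2}$, and $N^{-1/2}h(N\cdot)$ converges to a two-sided Brownian motion of variance $\chi$.
\item Fix $\delta,L>0$. Up to a negligible error in total variation, the spins in the region $\{|x|\le LN,\ \delta N\le|y|\le LN\}$ are independent of $(h(x))_{|x|\le LN}$, and have law $\pi^+$ in the lower part and $\pi^-$ in the upper part.
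\item Consider $n\le N^{10}$ variables bounded by one and indexed by distinct points. Suppose either that $Y_x$ is $\cW_x$-measurable and the measure is $\mu$, or that $Y_v$ depends on the spins within distance $k$ of $v$ and the measure is $\pi^\pm$ or the conditional law given $\gamma$. Then w.o.p.\ their sum is within $k^2\sqrt n$ of its mean.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A bubble surrounding $j$ sites of a column has length at least $2j$. By the Peierls bound, the probability that bubbles surround a quarter of a vertical segment decays exponentially in its length. Hence, beyond a distance from $\gamma$ with exponential tails, $\Sigma_x$ decreases with average slope at least $1/2$. With \eqref{eq:piece}, this gives the tail bounds. The other claims are Burkholder's inequality and Donsker's theorem for the renewal-reward process of the rises.

(ii) By (i), w.o.p.\ the relevant part of $\gamma$ lies in $\{|y|\le b\}$, and the heights are determined by the spins within distance $k$ of $\gamma$. Apply Lemma \ref{lem:coupling} and the translation invariance of $\pi^\pm$.

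(iii) Split the indices into classes with spacing $10k$. Within a class the variables are independent up to a negligible error. This follows from Lemma \ref{lem:coupling} and, for windows, from the exponential convergence to stationarity of an aperiodic renewal process with exponential tails. Conclude with Hoeffding's inequality.
\end{proof}

\subsection{Local moves}
Let $\D_vG$ be the value of $G$ when $\sigma_v$ is set to $+1$, minus its value when $\sigma_v$ is set to $-1$. We will need to express local changes of contours through these derivatives.

A \emph{move} is a pair $m=(A,A')$ of finite sets of dual edges such that $A\cup A'$ is connected and $A,A'$ have the same vertices of odd degree, zero or two in number. Its size is $|m|:=|A\cup A'|$. At most $C_0^n$ moves of size $n$ pass through a given vertex, after enlarging $C_0$. The move \emph{applies} to $\sigma$ if $\omega\cap(A\cup A')=A$. In that case $T_m\sigma$ is the finite modification of $\sigma$ in which $A$ is replaced by $A'$. Put
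\[
\bar q_m:=1\{m\text{ applies}\}\min\big(1,e^{-2\beta(|A'|-|A|)}\big).
\]
Let $\sP$ satisfy the DLR equations around $m$. Suppose that $\sigma'=T_m\sigma$ for a random move $m$, and that the laws of $\sigma$ and $\sigma'$ are both dominated by $\sP$. Then the conditional probability $q_m$ of the move $m$ given $\sigma$ satisfies
\begin{equation}\label{eq:Metro}
q_m\le\bar q_m .
\end{equation}
Indeed $q_m\le1$, and the image of $q_m\,d\sP$ under $T_m$ is at most $\sP$.

\begin{lemma}[Decomposition of a move]\label{lem:move}
To every move $m$ one can attach, covariantly under translations, sites $v_1,\dots,v_{n_m}$ in its bounding rectangle with $n_m\le2|m|^2$, local functions $s_j=\pm1$, and positive operators $\cR_{m,j}$ with the following properties. Here $q$ is any function supported where $m$ applies.
\begin{enumerate}[(i)]
\item $\cR_{m,j}q$ has the same mean as $q$, and vanishes when $\sigma_{v_j}=+1$. The operator $\cR_{m,j}$ is bounded on $L^2(\sP)$. The function $\cR_{m,j}\bar q_m$ depends only on spins next to or in the rectangle, and is at most $2e^{4\beta}$.
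\item $\sP\big(q\,(G\circ T_m-G)\big)=\sum_j\sP\big(\cR_{m,j}(s_jq)\,\D_{v_j}G\big)$.
\item If $q\ge0$ and $p\in\{1,2\}$, then $\sP\big(q\,|G\circ T_m-G|^p\big)\le n_m^{p-1}\sum_j\sP\big(\cR_{m,j}q\;|\D_{v_j}G|^p\big)$.
\end{enumerate}
\end{lemma}

The important point is that the bound $2e^{4\beta}$ does not depend on $m$. The proof is in Appendix \ref{app:move}.

\section{Tightness of \texorpdfstring{$(u^N)_{N\ge1}$}{u}}

For an invariant function $G$, set $\cE(G):=\sum_e\mu\big((\nabla_eG)^2\big)$. This quantity does not depend on the column at which the height is pinned. This section is devoted to the following result.

\begin{theorem}\label{thm:tight}
For every $t$, the heights $h_t(x)$ are almost surely well defined. Modulo vertical translations, $(\sigma_t)$ is stationary and reversible. Its semigroup $(P_t)$ on $L^2(\mu)$ has Dirichlet form $\cE$, with domain $\{\cE<\infty\}$. For all $p\ge2$,
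\begin{equation}\label{eq:Holder}
\|h_t(x)-h_s(x')\|_p\le C_p\big((1+|t-s|)^{1/6}+|x-x'|^{1/2}\big),
\end{equation}
and $(u^N)_{N\ge1}$ is tight.
\end{theorem}

\subsection{Moment estimates for the observables}
Let $\Phi\in C_c^\infty(\R^2)$ be even in $y$ and independent of $y$ near the horizontal axis, and let $\varphi:=\Phi(\cdot,0)$. Let $\Psi_1,\Psi_2\in C_c^\infty(\R^2)$ vanish near the axis. Let $f_1,f_2$ be local functions with $\pi^+(f_i)=0$. Write $\tilde f_i$ for $f_i$ below the axis, and for $\sigma\mapsto-f_i(-\sigma)$ above it. For $c\in\R$ and $z_v:=(v-ce_2)/N$, define
\begin{equation}
\cX(\sigma,c):=\frac12\sum_v\Phi(z_v)\sigma_v+\frac1N\sum_{v,i}\Psi_i(z_v)\,\tau_v\tilde f_i+m_*cN\int\varphi .
\end{equation}
We centre this observable on the interface by setting $\cX_N(\sigma):=\cX(\sigma,\bar h)$, where $\bar h:=N^{-1}\sum_{x=1}^Nh(x)$. Then $\cX_N-m_*Nh(0)\int\varphi$ is invariant. Finally, put
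\[
\Gamma_N:=\sum_ec_e\big(\cX_N(\sigma^e)-\cX_N(\sigma)\big)^2,\qquad
\mathcal I:=\int_{\R^2}\Big\|\sum_i\big(\partial_i\Phi(z)\nabla M_i+\Psi_i(z)\nabla\mathbf f_i\big)\Big\|_{\mathbb H}^2dz .
\]
Let $J^i$ be the projection of $\nabla M_i$ in $\mathbb H$ onto the orthogonal complement of all the $\nabla\mathbf f$. By \eqref{eq:GK} and the lattice symmetries,
\begin{equation}\label{eq:J}
\langle J^i,J^j\rangle_{\mathbb H}=\langle J^i,\nabla M_j\rangle_{\mathbb H}=\varsigma\,1\{i=j\}.
\end{equation}

\begin{lemma}\label{lem:obs}
The following holds under $\mu$, for every $p<\infty$.
\begin{enumerate}[(i)]
\item $\|\cX_N-m_*N^{3/2}X_N(\varphi)\|_p\le C_pN^{5/4}$, and the same is true of $\cX(\cdot,0)$.
\item $\Gamma_N$ is bounded in $L^p$, and converges to $2\mathcal I$ in $L^p$.
\item For given $\varphi$, the infimum of $\mathcal I$ over $\Phi,\Psi_i,f_i$ is $m_*^2\kappa|\varphi|_{1/2}^2$.
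\end{enumerate}
\end{lemma}

\begin{proof}
The bounds of this proof hold w.o.p.\ simultaneously for all $|c|\le b$, as one sees by using a grid of mesh $N^{-2}$. They therefore apply to $c=\bar h$, and are insensitive to the choice of anchoring.

(i) The terms containing $f_i$ add up to $O(N)$. Given $\gamma$, the mean of $\sigma_v$ is $\pm m_*$ up to a negligible error, except at $N^{1+O(\eps)}$ sites. By Lemma \ref{lem:static}(iii), we may thus replace $\sigma_{(x,y)}$ by $m_*$ for $y\le h(x)$ and by $-m_*$ for $y>h(x)$, at a cost $N^{1+O(\eps)}$. Since $\Phi$ is even and flat near the axis, the column $x$ then contributes $m_*\varphi(x/N)(h(x)-c)+O(1)$. The terms in $c$ cancel.

(ii) The derivative $\partial_c\cX$ involves only spins at macroscopic distance from the axis. If these are replaced by their means, the derivative of the first sum is $-m_*N\int\varphi+O(1)$, which cancels that of the last term. So $|\partial_c\cX|\le N^{O(\eps)}$ w.o.p., by Lemma \ref{lem:static}, and this persists after one exchange. We always have $|\partial_c\cX|\le CN$, and
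\[
\sum_e\big(\bar h(\sigma^e)-\bar h(\sigma)\big)^2\le CN^{-2}\sum_{x=1}^N\rho(x)^3 .
\]
Therefore the variation of $\bar h$ contributes $N^{-1/2+O(\eps)}$ to $\Gamma_N^{1/2}$, in every $L^p$. At fixed $c$, an exchange changes $\cX$ by $N^{-1}$ times a bounded local function, whose coefficients are $\partial_i\Phi$ and $\Psi_i$, up to $O(N^{-2})$. Only $O(N^2)$ edges contribute, so this part of $\Gamma_N$ is bounded. It converges to $2\mathcal I$ by Lemma \ref{lem:static}(ii)--(iii), since $\pi^+(c_e(G(\sigma^e)-G)^2)=2\|\nabla_eG\|_2^2$.

(iii) By \eqref{eq:J}, the infimum over $\Psi_i$ and $f_i$ is $\varsigma\int|\nabla\Phi|^2$. Its infimum over $\Phi$ is $2\varsigma|\varphi|_{1/2}^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tight}}
Let $\sigma^n$ be the dynamic in which exchanges occur only inside $[-n,n]\times[h(n+1)-n,h(n+1)+n]$, driven by the same clocks as $\sigma$. If we pin $h(n+1)=0$, it is a mixture of finite stationary reversible chains. The Lyons--Zheng decomposition \cite{LZ} then gives, for $t\le T$,
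\begin{equation}\label{eq:LZ}
\cX_r(\sigma^n_t)-\cX_r(\sigma^n_0)=\tfrac12\cM_t-\tfrac12\big(\hat\cM_T-\hat\cM_{T-t}\big).
\end{equation}
Here $\cM$ and $\hat\cM$ are the Dynkin martingales of $\cX_r$ for the chain and for its time reversal, and they have the same law. The bracket of $\cM$ grows at rate at most $\Gamma_r$. The sum of the $p$-th powers of its jumps has mean at most $Ct\,\mu(\Gamma_r^{p/2})$. By the Burkholder--Rosenthal inequality and Lemma \ref{lem:obs}(ii),
\begin{equation}\label{eq:incr}
\|\cX_r(\sigma^n_t)-\cX_r(\sigma^n_0)\|_p\le C_p\sqrt{1+t},
\end{equation}
uniformly in $r$ and $n$. Take $\int\varphi=1$ and $f_i=0$. By Lemmas \ref{lem:obs}(i) and \ref{lem:static}(i), the invariant function $\cX_r-m_*rh(0)$ is $O(r^{3/2})$ in $L^p$. By stationarity,
\[
\|h^n_t(0)-h^n_0(0)\|_p\le C_p\big(r^{-1}\sqrt{1+t}+\sqrt r\big).
\]
The choice $r=\lceil(1+t)^{1/3}\rceil$, together with the static bound, yields \eqref{eq:Holder} for $h^n$. We obtained it with the box centred at the column $0$; the same argument applies at any column, since the position of the box played no role.

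We now let $n\to\infty$. By finite speed of propagation, $\sigma^n_t$ and $\sigma_t$ agree on any finite set with probability tending to one. Given $\delta>0$, choose $K$ such that $\mathbb P(|h^n_t(x)|>K)\le\delta$ for all $n$. For each $K'>K$, the largest maximizer of $\Sigma_x(\sigma_t)$ on $[-K',K']$ then lies in $[-K,K]$ with probability at least $1-\delta$. These events decrease with $K'$. It follows that $h_t(x)$ is well defined, and equals $h_t^n(x)$ with probability tending to one. Hence \eqref{eq:Holder} holds, and tightness follows from Kolmogorov's criterion.

The recentred configurations have law $\mu$ and converge locally in probability. By approximation with local functions, $G(\sigma_t^n)\to G(\sigma_t)$ in $L^2$ for every $G\in L^2(\mu)$. So the semigroups converge strongly, and $(P_t)$ is symmetric. The form $\cE_n$ of $\sigma^n$ satisfies $\cE_n\le\cE$. If $G_n\to G$ weakly, then $\liminf\cE_n(G_n)\ge\cE(G)$, by lower semicontinuity for each edge and Fatou's lemma. Thus $\cE_n\to\cE$ in the sense of Mosco. This is equivalent to strong convergence of the associated semigroups \cite{Mosco}, and identifies the form of $(P_t)$. \qed

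\smallskip
We record one more consequence of \eqref{eq:incr} and Lemma \ref{lem:obs}(i), obtained with $r=KN$. If $\int\varphi=1$ and $\varphi_K:=K^{-1}\varphi(\cdot/K)$ for an integer $K\ge1$, then every limit point $u$ of $(u^N)$ satisfies
\begin{equation}\label{eq:zero}
\|u_t(\varphi_K)-u_0(\varphi_K)\|_2\le C\sqrt t/K .
\end{equation}

\section{Regularity of the chemical potential}

In the next three sections $G=G_N$ is a sequence of functions with $\|G\|_\infty\le N^3$. For a site $v$, let $v^*$ be the first site $v+je_1$, $j\ge0$, that carries a minus spin. The \emph{chemical potential} of $G$ is the random field
\begin{equation}
U(v):=\D_{v^*}G .
\end{equation}
Tile the half-plane $\{x\ge1\}$ with squares $B$ of side $b$. Let $B(v)$ be the square containing $v$, and let $U_B$ be the average of $U$ over $B$.

\begin{lemma}[Gradient bounds]\label{lem:grad}
Let $\sP$ be $\mu$ or $\pi^+$, and compute $\cE$ under $\sP$. With sums over adjacent sites or squares in $[1,N^{10}]\times[-N^{10},N^{10}]$,
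\begin{align}
\sum_{v\sim v'}\|U(v)-U(v')\|_2^2&\le CN^\eps\,\cE(G)+o(1),\label{eq:U1}\\
\sum_{B\sim B'}\|U_B-U_{B'}\|_2^2&\le C\,\cE(G)+o(1),\label{eq:U2}
\end{align}
where $C$ depends only on $\beta$.
\end{lemma}

\begin{proof}
For $e=\{v,v'\}$, put $d_e:=1+|v^*-v|+|v'^*-v'|$. If $v^*\ne v'^*$, these two sites are joined by a simple path $z_0=v^*,\dots,z_n=v'^*$, with $n\le d_e$, made of $e$ and horizontal segments. Its inner sites carry plus spins. Let $\eta_j$ be obtained from $\sigma$ by making $z_j$ the only minus spin of the path. Then $U(v)-U(v')=G(\eta_n)-G(\eta_0)$. Consecutive $\eta_j$ differ by one exchange, and $\eta_j$ differs from $\sigma$ at no more than three sites.

Given $e$ and $d_e=d$, there are at most $d$ possible paths. For each of them, the change of variables $\sigma\mapsto\eta_j$ has bounded density. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:weighted}
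\sP\Big(\sum_ed_e^{-5}|U(v)-U(v')|^2\Big)\le C\sum_{d\ge1}d^{-5}d^3\,\cE(G)\le C\cE(G).
\end{equation}
By the DLR equations, the minus sites in $\{x\ge1\}$ dominate a Bernoulli field of positive density. Since $d_e$ is decreasing in the set of minus sites, w.o.p.\ we have $d_e^5\le N^\eps$ for all $e$, and $\sum_{e\subset B\cup B'}d_e^5\le Cb^2$ for all $B\sim B'$. The first bound gives \eqref{eq:U1}. The second gives \eqref{eq:U2}, because $|U_B-U_{B'}|\le b^{-1}\sum_{e\subset B\cup B'}|U(v)-U(v')|$. The exceptional events are harmless, as $|U|\le2N^3$.
\end{proof}

\begin{corollary}\label{cor:pos}
We have $0<\varsigma<\infty$.
\end{corollary}

\begin{proof}
Finiteness is clear. For positivity (compare \cite{SY}), take under $\pi^+$
\[
G=\frac12\sum_v\Phi(v/N)\sigma_v+\frac1N\sum_{v,i}\partial_i\Phi(v/N)\tau_vf_i ,
\]
with $\Phi\neq0$ smooth and compactly supported in $\{x>0\}$. Then $U(v)=\Phi(v/N)+O(1/N)$ in $L^2$, so the left side of \eqref{eq:U2} tends to $\int|\nabla\Phi|^2$. The limit of $\cE(G)$ can be made arbitrarily close to $\varsigma\int|\nabla\Phi|^2$. Hence $C\varsigma\ge1$.
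\end{proof}

Let $\Lambda$ be a rectangle. Then $E_\Lambda$ commutes with $\D_v$ and $\nabla_e$ whenever these act on sites that lie in $\Lambda$ together with their neighbours, and, under $\mu$, outside the column $0$. So, at distance $k$ from the boundary of $\Lambda$, the chemical potential of $E_\Lambda G$ equals $E_\Lambda U$ w.o.p. By Jensen's inequality, all our $L^2$ bounds pass from $G$ to $E_\Lambda G$ there.

From now on we fix $L>0$ and put $\Omega:=(0,L)\times(-L,L)$. The next lemma uses distant spins as a reservoir to bound $U$ itself.

\begin{lemma}[Crude bound]\label{lem:crude}
Suppose that $\cE(G)\le C$ under $\mu$, and let $\Lambda_1:=[-N^2,N^2]^2$. Then the chemical potential $U_1$ of $E_{\Lambda_1}G$ satisfies
\begin{equation}\label{eq:U3}
\Big\|\max_{v\in N\Omega}|U_1(v)|\Big\|_2\le CN^\eps .
\end{equation}
\end{lemma}

\begin{proof}
On a rectangle with sides comparable to $n$, the square of the oscillation of a function is at most $C\log n$ times its Dirichlet sum. By \eqref{eq:U1}, the oscillation of $U$ over $[1,N^{10}]\times[-N^{10},N^{10}]$ is therefore $O(N^\eps)$ in $L^2$.

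Let $S$ be the set of even sites in $[N^3,N^{10}]^2$. Given the other spins, those in $S$ are independent, and $\sigma_v=-1$ with a probability $p_v$ bounded away from $0$ and $1$. Put $w_v:=1\{\sigma_v=-1\}/p_v$ and $V:=|S|^{-1}\sum_{v\in S}w_vU(v)$. The average of the $w_v$ is $1+O(N^{-10})$ in $L^2$. Hence $\|\max_{N\Omega}|U-V|\|_2\le CN^\eps$.

Let $\zeta_v:=1\{\sigma_v=1\}/(1-p_v)-w_v$. Averaging over $\sigma_v$ gives $E_{\Lambda_1}[w_vU(v)]=E_{\Lambda_1}[\zeta_vG]$. The $\zeta_v$ are bounded and orthogonal, so $\|E_{\Lambda_1}V\|_2\le CN^{-7}$. The claim follows by applying $E_{\Lambda_1}$ to $U-V$.
\end{proof}

\section{Convergence to the Gibbs--Thomson condition}

Here we relate the chemical potential on the axis to the curvature of the interface. We work under $\mu$. For $\varphi\in C_c^\infty((0,L))$, set
\[
U(\varphi):=\frac1N\sum_x\varphi(x/N)\,U_{B(x,0)} .
\]

\begin{proposition}\label{prop:GT}
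Assume that $\|G\|_2\le CN^{3/2}$, that the sum in \eqref{eq:U1} over $N\Omega$ is $O(N^\eps)$, and that $U$ satisfies \eqref{eq:U3}. Let $\delta>0$ and $\Lambda:=N\Omega\cap\{|y|\ge\delta N\}$. Then
\begin{enumerate}[(i)]
\item $E_\Lambda U(\varphi)$ is bounded in $L^2(\mu)$;
\item $m_*\chi\,\mu(U(\varphi))+N^{-3/2}\mu\big(G\,X_N(\varphi'')\big)\to0$.
\end{enumerate}
\end{proposition}

Part (i) removes the loss in \eqref{eq:U3}, which will be essential in Section \ref{sec:bulk}.

\subsection{Exchanging two pieces}
Let $x_1<x_2<\cdots$ be the positive breaks. Let $a_i$ be the piece starting at $x_i$, and put $g_i:=y(a_i)-y(a_{i+1})$. Set $g^x:=g_i$ if $x=x_i$, and $g^x:=0$ if $x$ is not a break.

Exchanging $a_i$ and $a_{i+1}$ preserves the law of the pieces, preserves $x_i$, and changes the sign of $g_i$. It turns $\gamma$ into an interface $\gamma'$. Coupling the bubbles by Lemma \ref{lem:coupling}, we obtain a configuration $\sigma'$. For every polynomially bounded invariant function $\tilde G$, and every bounded weight $w$ depending only on $i$ and $x_i$,
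\begin{equation}\label{eq:swap}
\mathbb E\big[w\,g_i\,\tilde G(\sigma)\big]=-\tfrac12\,\mathbb E\big[w\,g_i\,(\tilde G(\sigma')-\tilde G(\sigma))\big].
\end{equation}
We have $\sigma'=T_m\sigma$ for a random move $m=(A,A')$. The set $A$ consists of the part of $\gamma$ strictly between $x_i$ and $x_{i+2}$, together with the bubbles of $\sigma$ in $\cK$. The set $A'$ is defined in the same way from $\sigma'$. Note that $|g_i|\le|m|$.

By \eqref{eq:Peierls}, for any fixed $\alpha$ and large $\beta$, the conditional mean of $e^{\alpha|\cK|}$ given the pieces is at most $2^{|V(\gamma)\triangle V(\gamma')|}$. With \eqref{eq:piece}, it follows that $|m|$ has exponential tails whose rate tends to infinity with $\beta$. We choose $\beta_0$ such that
\begin{equation}\label{eq:small}
\mathbb P(|m|>\eps\log N)\le CN^{-100}.
\end{equation}

\begin{lemma}\label{lem:source}
There are $\cW_x$-measurable functions $I^x_v$, indexed by the sites $v$ of the window and covariant in $x$, such that $I^x_v=0$ when $\sigma_v=+1$, $\sum_v|I_v^x|\le N^{O(\eps)}$, and
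\[
\mu(g^x\tilde G)=\mu\Big(\sum_vI^x_v\,\D_v\tilde G\Big)+O(N^{-20})
\]
for every invariant function $\tilde G$ with $\|\tilde G\|_\infty\le CN^6$.
\end{lemma}

\begin{proof}
Pin $h(x-k-1)=0$, so that the window is a fixed square. Given $\sigma$, the decorations are independent, and $\sC$ is present with probability $\phi/(1+\phi)$, where $\phi=\phi(\sC,\gamma)$; see Appendix \ref{app:DLR}. W.o.p.\ all pieces, bubbles and decorations near the window have size at most $k/10$, and $\gamma$ crosses the window within vertical distance $k/4$ of its centre. On this event the central part of $\gamma$ can be read from the window. So $g^x$ coincides w.o.p.\ with a function of the window and of independent randomness. We may therefore replace $\tilde G$ by $\mu(\tilde G\,|\,\cW_x)$, with a negligible error.

Apply \eqref{eq:swap} to this function, with $w=1\{x_i=x\}$, and sum over $i$. By \eqref{eq:small}, we may keep only the moves of size at most $\eps\log N$ starting within distance $k/2$ of the centre. There are $N^{O(\eps)}$ of them, and their conditional probabilities obey \eqref{eq:Metro}. Lemma \ref{lem:move} then gives the formula for $\mu(\tilde G\,|\,\cW_x)$, with coefficients bounded as claimed. Finally, $\D_v$ commutes with $\mu(\cdot\,|\,\cW_x)$ at the sites involved, so this conditional expectation can be transferred to the coefficients.
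\end{proof}

\subsection{Proof of Proposition \ref{prop:GT}}
Let $Z$ be a function of the spins in $\Lambda$, with $\|Z\|_2\le1$ and $\|Z\|_\infty\le CN^3$. We compute in two ways the quantity
\[
\Theta:=\frac1N\,\mathbb E\Big[ZG\sum_i\varphi(i\bar\ell/N)\,g_i\Big].
\]
All the errors below are uniform in $Z$.

First, $-g_i$ is the second difference of the heights at the breaks. W.o.p., for $i\le CN$, we have $|x_i-i\bar\ell|\le N^{1/2+\eps}$, and the height at $x_i$ is within $N^{1/4+O(\eps)}$ of $h(\lfloor i\bar\ell\rfloor)$. Two summations by parts show that, w.o.p.,
\[
\Big|N^{1/2}\sum_i\varphi(i\bar\ell/N)g_i+\bar\ell X_N(\varphi'')\Big|\le N^{-1/4+O(\eps)}.
\]
Therefore
\begin{equation}\label{eq:first}
\Theta=-\bar\ell N^{-3/2}\mu\big(ZG\,X_N(\varphi'')\big)+o(1).
\end{equation}

For the second computation, note that w.o.p.\ the relevant windows lie in $\{|y|\le b\}$, where $\D_v(ZG)=Z\D_vG$. We make three replacements.

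We begin by replacing $\varphi(i\bar\ell/N)$ with $\varphi(x_i/N)$. The difference is a weight allowed in \eqref{eq:swap}, and is $O(N^{-1/2+\eps})$ w.o.p. Use \eqref{eq:small} and Lemma \ref{lem:move}(iii) with $p=1$, as in the last proof. The error is at most $N^{-1/2+O(\eps)}\|Z\|_2\|\max_{N\Omega}|U|\|_2+o(1)=o(1)$. By Lemma \ref{lem:source},
\[
\Theta=\frac1N\sum_x\varphi(x/N)\,\mu\Big(Z\sum_vI_v^x\,U(v)\Big)+o(1).
\]

Next we replace $U(v)$ with $U_{B(x,0)}$. The one-dimensional Sobolev inequality in each column, and the Poincar\'e inequality for the column averages, give pointwise
\[
\sum_{x:\,\varphi(x/N)\ne0}\ \max_{|x'-x|\le k,\,|y|\le b}|U(x',y)-U_{B(x,0)}|^2\le Ckb\sum_{v\sim v'\in N\Omega}|U(v)-U(v')|^2 .
\]
By the Cauchy--Schwarz inequality, the error is at most $N^{O(\eps)}(b/N)^{1/2}=o(1)$.

Last, we replace $Y_x:=\sum_vI_v^x$ with its mean $c_N$, which does not depend on $x$, $G$ or $Z$. By Lemma \ref{lem:static}(iii), the sum of $\varphi(x/N)(Y_x-c_N)$ along the side of a square is w.o.p.\ at most $N^{O(\eps)}\sqrt b$. By \eqref{eq:U3}, the error is at most $N^{O(\eps)}b^{-1/2}$. We conclude that
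\begin{equation}\label{eq:second}
\Theta=c_N\,\mu\big(Z\,U(\varphi)\big)+o(1).
\end{equation}

To identify $c_N$, take $Z=1$ and $G=\frac12\sum_v\Phi(v/N)\sigma_v$, with $\Phi$ as in Lemma \ref{lem:obs}, supported in $\Omega$, and with trace $\varphi$. Then $U(v)=\Phi(v^*/N)$, and all our assumptions hold. By Lemma \ref{lem:obs}(i), the limit of \eqref{eq:first} is $\bar\ell m_*\chi\int\varphi^2$, while $\mu(U(\varphi))\to\int\varphi^2$. Hence $c_N\to\bar\ell m_*\chi>0$.

For general $G$, part (ii) now follows with $Z=1$. By Lemma \ref{lem:static}(ii), $\|ZX_N(\varphi'')\|_2\le C$. So \eqref{eq:first} is bounded, and therefore so is $\mu(ZU(\varphi))$. If $\|E_\Lambda U(\varphi)\|_2\ge1$, we may take $Z=E_\Lambda U(\varphi)/\|E_\Lambda U(\varphi)\|_2$. This proves (i). \qed

\section{Lower bound on the energy in the bulk}\label{sec:bulk}

In this section the underlying measure is $\pi:=\pi^+$, and $Q$ is an open rectangle with closure in $\{x>0\}$. By spin-flip symmetry, the result also holds for $\pi^-$.

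\begin{proposition}\label{prop:bulk}
Assume that $\sum_{e\subset NQ}\|\nabla_eG\|_2^2\le C$, that the sum in \eqref{eq:U1} over $NQ$ is $O(N^\eps)$, and that
\begin{equation}\label{eq:sharp}
\int_Q\|U_{B(Nz)}\|_2^2\,dz\le C_1^2 .
\end{equation}
Assume also that $z\mapsto\pi(U_{B(Nz)})$ converges in $L^2(Q)$ to some $\bar U\in H^1(Q)$. Then
\[
\liminf_{N\to\infty}\sum_{e\subset NQ}\|\nabla_eG\|_2^2\ge\varsigma\int_Q|\nabla\bar U|^2 .
\]
\end{proposition}

Translate the two components of $J^i$ to obtain a function $J^i_e$ for every edge $e$. The orthogonality defining $J^i$ reads
\begin{equation}\label{eq:divfree}
\sum_e\pi(J_e^i\,\nabla_ef)=0\qquad\text{for every local function }f .
\end{equation}
We will apply this to $f=E_RG$, where $R$ is a square of side $n=\lfloor\delta N\rfloor$. We first study the boundary terms that arise.

\subsection{The boundary terms}
Consider a square $R$ of side $n$ containing the origin, with the origin at distance at most two from $R^c$. Its \emph{type} is the side nearest to the origin together with the distance to that side. For $a\in L^2(\pi)$ and a bounded sequence of Lipschitz functions $\psi_N\to\psi$, supported in a fixed compact subset of $Q$ and with bounded Lipschitz constants, put
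\[
\Theta_N:=N^{-2}\sum_{z\in\Z^2}\psi_N(z/N)\,\pi\big(\tau_za\cdot\D_zE_{R+z}G\big).
\]

\begin{lemma}\label{lem:bdry}
Under the assumptions of Proposition \ref{prop:bulk}, $\Theta_N$ is bounded uniformly in the position of $R$. Suppose that the type is fixed, and that the distance from the origin to the corners of $R$ tends to infinity. Then for every $K$,
\[
\limsup_{N\to\infty}\Big|\Theta_N-\alpha_K\int\psi\,\bar U\Big|\le C_1\|\psi\|_\infty\,\delta_K .
\]
The numbers $\alpha_K$ and $\delta_K$ do not depend on $G$ or $\psi$, and $\delta_K\to0$ as $K\to\infty$.
\end{lemma}

\begin{proof}
\emph{Representation by moves.} Let $\Delta:=R\setminus\{0\}$. Then
\[
\pi(a\,\D_0E_RG)=\pi\big(a^R\,\mathrm{Cov}(\sigma_0,G\,|\,\sigma_\Delta)\big),\qquad a^R:=\frac{2E_\Delta a}{\mathrm{Var}(\sigma_0\,|\,\sigma_\Delta)},
\]
and $\|a^R\|_2\le C\|a\|_2$. Let $\sigma,\sigma'$ be independent given their common restriction to $\Delta$. The covariance is the conditional mean of $2\sigma_01\{\sigma_0\ne\sigma'_0\}G(\sigma)$.

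Suppose that $\sigma_0\neq\sigma_0'$, and fix a neighbour of the origin in $\Delta$ according to the type. The dual edge between these two sites belongs to $\omega\triangle\omega'$; let $\Upsilon$ be its component in $\omega\triangle\omega'$. Let $A$ be the union of the bubbles of $\sigma$ that meet $\Upsilon$, and let $m:=(A,A\triangle\Upsilon)$. The set $A\cup\Upsilon$ is connected and contained in $\omega\cup\omega'$. By \eqref{eq:Peierls}, we may choose $\beta_0$ such that \eqref{eq:small} holds for this move too.

No edge of $\Upsilon$ separates two sites of the connected set $\Delta$. So, if $|\Upsilon|\le\eps\log N$, the set enclosed by $\Upsilon$ (modulo two) contains the origin and avoids $\Delta$. Reverse the spins of this set in both copies. This preserves $\omega\triangle\omega'$ and the total length of the contours, so it is an involution that preserves the joint law. It changes the sign of $\sigma_0$, and sends $\sigma$ to $T_m\sigma$. Consequently
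\begin{equation}\label{eq:rep}
\pi(a\,\D_0E_RG)=-\sum_{|m|\le\eps\log N}\pi\big(a^R\sigma_0\,q_m^R\,(G\circ T_m-G)\big)+O(N^{-20}),
\end{equation}
where $q^R_m$ is the conditional probability of the move $m$ given $\sigma$. We have $\sum_mq_m^R\le1$, and $q_m^R\le\bar q_m$ by \eqref{eq:Metro}.

We will also use the following consequence of the Poincar\'e inequality in squares of side $3b$. Uniformly in $|v|\le k$, with $z$ ranging over the support of $\psi_N(\cdot/N)$,
\begin{equation}\label{eq:Poincare}
N^{-2}\sum_z\|U(z+v)-U_{B(z)}\|_2^2\le CN^\eps(b/N)^2 .
\end{equation}

\emph{Large moves.} By the Cauchy--Schwarz inequality and Lemma \ref{lem:move}(iii), the moves with $|m|>K$ contribute to \eqref{eq:rep} at most
\[
C\|a\|_2\Big(\sum_{K<|m|\le\eps\log N}n_m\sum_j\pi\big(\cR_{m,j}\bar q_m\;U(v_j)^2\big)\Big)^{1/2}.
\]
Let $\lambda_K:=\sum_{K<|m|\le\eps\log N}n_m\sum_j\cR_{m,j}\bar q_m$. This function has range at most $k$, and is bounded by $N^{O(\eps)}$. For $m=(A,A')$,
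\[
\pi(\bar q_m)\le\min\big(\pi(A\subset\omega),\pi(A'\subset\omega)\big)\le\vartheta^{|m|}.
\]
Therefore $\pi(\lambda_K)\le C\sum_{s>K}s^4(C_0\vartheta)^s$, which tends to $0$ as $K\to\infty$.

Now average over the translations $z$. By \eqref{eq:Poincare}, we may replace $U(z+v_j)^2$ by $2U_{B(z)}^2$ with an error $o(1)$. By Lemma \ref{lem:static}(iii), w.o.p.\ the average of $\tau_z\lambda_K$ over each square $B$ is at most $\pi(\lambda_K)+o(1)$. With \eqref{eq:sharp}, the contribution of the large moves to $\Theta_N$ is at most $C_1\|\psi\|_\infty\delta_K+o(1)$, where $\delta_K\to0$. The case $K=0$ proves the uniform bound.

\emph{Small moves.} For fixed $m$, Lemma \ref{lem:move}(ii) writes the corresponding term of \eqref{eq:rep} as $\sum_j\pi(I_j^R\,U(v_j))$, with $I_j^R:=-\cR_{m,j}(s_ja^R\sigma_0q_m^R)$. The function $q_m^R$ is a finite sum of products of a local indicator and the conditional probability, given $\sigma_\Delta$, of a local event.

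The set $\Delta$ is contained in a fixed half-plane with the origin removed, and eventually contains every finite subset of it. By martingale convergence, $a^R$ and $q^R_m$ converge in $L^2$. Hence $I_j^R$ converges in $L^2$ to some $I_j$. By \eqref{eq:Poincare} and \eqref{eq:sharp}, we may replace $U(z+v_j)$ by $U_{B(z)}$, and $I_j^R$ by $I_j$. By the mean ergodic theorem, the average of $\tau_zI_j$ over $B$ tends to $\pi(I_j)$ in $L^2$. The limit of this contribution is thus $\pi(I_j)\int\psi\bar U$. Summing over $j$ and over $|m|\le K$ defines $\alpha_K$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:bulk}}
For $\Psi\in C_c^\infty(Q)$, put $\mathcal J^i_N(\Psi,G):=N^{-1}\sum_e\Psi(e/N)\,\pi(J_e^i\nabla_eG)$. We claim that
\begin{equation}\label{eq:claim}
\lim_{N\to\infty}\mathcal J_N^i(\Psi,G)=\varsigma\int\Psi\,\partial_i\bar U .
\end{equation}
This is enough. Indeed, by \eqref{eq:J} and the Cauchy--Schwarz inequality, \eqref{eq:claim} implies
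\[
\varsigma\int\sum_i\Psi_i\,\partial_i\bar U\le\Big(\varsigma\int\sum_i\Psi_i^2\Big)^{1/2}\liminf_{N\to\infty}\Big(\sum_{e\subset NQ}\|\nabla_eG\|_2^2\Big)^{1/2},
\]
and we let $\Psi_i\to\partial_i\bar U$ in $L^2$.

By the same inequality, it suffices to prove \eqref{eq:claim} for $\Psi=\psi*\delta^{-2}1_{[0,\delta]^2}$, with $\psi\in C_c^\infty(Q)$ and $\delta$ small. Let $R_z:=z+[0,n)^2$. Call an edge \emph{inner} if its ends and their neighbours lie in $R_z$. Call it a \emph{boundary} edge if it touches $R_z$ and is not inner. Applying \eqref{eq:divfree} to $E_{R_z}G$ gives
\begin{equation}\label{eq:cut}
\sum_{e\text{ inner}}\pi\big(E_{R_z}J_e^i\cdot\nabla_eG\big)=-\sum_{e\text{ boundary}}\pi\big(J^i_e\,\nabla_eE_{R_z}G\big).
\end{equation}
Multiply this identity by $\psi(z/N)/(Nn^2)$, and sum over $z$.

On the left side, for each $e$, all but a vanishing fraction of the squares containing $e$ contain a given neighbourhood of $e$. So the coefficient of $N^{-1}\nabla_eG$ is $\Psi(e/N)J^i_e+o(1)$ in $L^2$, uniformly in $e$. There are $O(N^2)$ edges, and the energy is bounded. Hence the left side is $\mathcal J^i_N(\Psi,G)+o(1)$.

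On the right side, write an exchange as two spin flips and change variables. Each term becomes a sum of at most two terms $\pi(\tau_va\cdot\D_vE_{R_z}G)$, where $v\in R_z$ is an end of $e$, and $a$ belongs to a fixed finite subset of $L^2(\pi)$. The right side is therefore $N/n^2$ times a sum of $O(n)$ quantities of the form $\Theta_N$, in which $\psi_N$ is a translate of $\psi$. By Lemma \ref{lem:bdry} and dominated convergence along the four sides,
\[
\limsup_{N\to\infty}\big|\mathcal J^i_N(\Psi,G)-\Lambda_K(\bar U)\big|\le CC_1\delta_K .
\]
Here $\Lambda_K$ is a continuous linear form on $L^2(Q)$ that does not depend on $G$.

This applies in particular to $\frac12\sum_v\Phi(v/N)\sigma_v$, for $\Phi\in C_c^\infty(Q)$. For this function the limiting potential is $\Phi$, one may take $C_1=\|\Phi\|_{L^2}+1$, and \eqref{eq:J} shows that $\mathcal J_N^i$ tends to $-\varsigma\int\Phi\,\partial_i\Psi$. Letting $\Phi\to\bar U$ in $L^2(Q)$, we find
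\[
\Big|\Lambda_K(\bar U)+\varsigma\int\bar U\,\partial_i\Psi\Big|\le C\delta_K .
\]
Letting $K\to\infty$ proves \eqref{eq:claim}. \qed

\section{Proof of the main results}

We first determine the two-point function. If $\varphi$ and $\psi$ have mean zero, Lemma \ref{lem:static}(i) gives $\mu(X_N(\varphi)X_N(\psi))\to\chi\langle\varphi,\psi\rangle_{-1}$.

\begin{proposition}\label{prop:two}
For test functions $\varphi,\psi$ of mean zero and $t\ge0$,
\[
\mu\big(X_N(\psi)\,P_{N^3t}X_N(\varphi)\big)\longrightarrow\chi\langle\psi,e^{-t\cA}\varphi\rangle_{-1}.
\]
\end{proposition}

\begin{proof}
Convergence of Stieltjes transforms and of total masses implies weak convergence of spectral measures. By polarization, it is thus enough to prove convergence of the quadratic forms of the resolvents. In variational form, we must show that for $\lambda>0$,
\begin{multline}\label{eq:var}
\sup_F\big\{2\mu(FX_N(\varphi))-\lambda\|F\|_2^2-N^3\cE(F)\big\}\\
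\longrightarrow\sup_\phi\big\{2\chi\langle\phi,\varphi\rangle_{-1}-\lambda\chi|\phi|_{-1}^2-\kappa|\phi|_{1/2}^2\big\}.
\end{multline}
For the lower bound, take $F=\cX_N/(m_*N^{3/2})$, with a trace $\phi$ of mean zero, and use Lemma \ref{lem:obs}.

For the upper bound, let $F_N$ be the maximizer. Both $\|F_N\|_2$ and $N^3\cE(F_N)$ are bounded. Along any subsequence we can extract a further one such that these quantities converge, say $N^3\cE(F_N)\to E$, and such that
\[
\mu(F_NX_N(\psi))\to\chi\langle\phi,\psi\rangle_{-1}
\]
for all $\psi$ of mean zero. The distribution $\phi$ satisfies $\chi|\phi|_{-1}^2\le\lim\|F_N\|_2^2$. It remains to prove that
\begin{equation}\label{eq:goal}
\kappa|\phi|_{1/2}^2\le E .
\end{equation}

Fix $\psi$ of mean zero, and $\Theta\in C_c^\infty(\R^2)$, even in $y$, with $\partial_x\Theta(\cdot,0)=\psi$. After a horizontal translation, we may assume that $\Theta$ is supported in $\Omega$. Truncate $F_N$ at the levels $\pm N$, multiply it by $N^{3/2}$, and apply $E_{\Lambda_1}$. Call the result $G$. Since $X_N(\psi'')$ is bounded in $L^4$ and is determined w.o.p.\ by the spins in $\Lambda_1$,
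\[
-N^{-3/2}\mu\big(GX_N(\psi'')\big)\to\chi\langle\phi,\psi\rangle_0 .
\]
The energy of $G$ in $N\Omega$ is at most $E+o(1)$. By Lemmas \ref{lem:grad} and \ref{lem:crude}, Proposition \ref{prop:GT} applies to $G$, and the sum in \eqref{eq:U2} over $N\Omega$ is bounded.

Let $\Lambda$ be as in Proposition \ref{prop:GT}. The $L^2(\mu)$-valued step function $z\mapsto E_\Lambda U_{B(Nz)}$ has bounded discrete Dirichlet energy. By Proposition \ref{prop:GT}(i), a weighted average of it along the axis is bounded. The discrete Poincar\'e and trace inequalities give
\begin{equation}\label{eq:pin}
\int_\Omega\|E_\Lambda U_{B(Nz)}\|_2^2\,dz\le C .
\end{equation}
Along a subsequence, $z\mapsto\mu(U_{B(Nz)})$ therefore converges in $L^2(\Omega)$ to some $\bar U\in H^1(\Omega)$, and its restriction to the axis converges weakly to the trace of $\bar U$. By Proposition \ref{prop:GT}(ii),
\begin{equation}\label{eq:trace}
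m_*\int\psi\,\bar U(\cdot,0)=\langle\phi,\psi\rangle_0 .
\end{equation}

Take a rectangle $Q$ with closure in $\Omega\cap\{y<-\delta\}$, and condition $G$ on the spins in the lower half of $\Lambda$. The assumptions of Proposition \ref{prop:bulk} are bounds on expectations of polynomially bounded functions of these spins, up to negligible errors. They hold under $\mu$, by \eqref{eq:pin} and Jensen's inequality. So they hold under $\pi^+$, by Lemma \ref{lem:static}(ii). Apply that proposition to $Q$ and to its mirror image, and let the two rectangles exhaust $\Omega$. We obtain
\[
\varsigma\int_\Omega|\nabla\bar U|^2\le E .
\]
On either half-plane, $|\int\psi\,\bar U(\cdot,0)|=|\int\nabla^\perp\Theta\cdot\nabla\bar U|$. Using the half on which $\bar U$ has less energy, we deduce from \eqref{eq:trace} that
\[
\langle\phi,\psi\rangle_0^2\le\frac{m_*^2E}{2\varsigma}\int_{y>0}|\nabla\Theta|^2 .
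\]
The infimum of the last integral over $\Theta$ is $|\psi|_{-1/2}^2$. By duality, this is \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The bounds on $\varsigma$ are Corollary \ref{cor:pos}. Let $u$ be a limit point of $(u^N)$, which exists by Theorem \ref{thm:tight}. Then $u_0$ has the required law. For $\varphi$ of mean zero, $u_t(\varphi)$ has variance $\chi|\varphi|_{-1}^2$, so it extends by continuity to the homogeneous Sobolev space $\dot H^{-1}$.

\smallskip\noindent\emph{The drift.}
By reversibility and Proposition \ref{prop:two},
\[
\|P_{N^3t}X_N(\varphi)-X_N(\psi)\|_2^2\to\chi\,|e^{-t\cA}\varphi-\psi|_{-1}^2 .
\]
Let $\psi$ approximate $e^{-t\cA}\varphi$. By the Markov property and stationarity, the conditional mean of $u_{s+t}(\varphi)$ given $(u_r)_{r\le s}$ is $u_s(e^{-t\cA}\varphi)$. Hence
\[
\cM_t(\varphi):=u_t(\varphi)-u_0(\varphi)+\int_0^tu_s(\cA\varphi)\,ds
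\]
is a continuous martingale with stationary increments. As $t\to0$,
\[
\mathbb E\big[(u_t(\varphi)-u_0(\varphi))^2\big]=2\chi\langle\varphi,(1-e^{-t\cA})\varphi\rangle_{-1}\sim2\kappa t|\varphi|_{1/2}^2 .
\]
It follows that $\mathbb E\langle\cM(\varphi)\rangle_t=2\kappa t|\varphi|_{1/2}^2$ for all $t$.

\smallskip\noindent\emph{The noise.}
We apply the Lyons--Zheng decomposition a second time. Take $\cX_N$ with trace $\varphi$. Choose $n=n(N)$ so large that replacing $\sigma$ by $\sigma^n$ does not affect the limit of $u^N$, and that the box of $\sigma^n$ contains, with probability tending to one, all the edges contributing to $\Gamma_N$. Divide the two martingales in \eqref{eq:LZ} by $m_*N^{3/2}$, and speed up time by $N^3$.

By Lemma \ref{lem:obs}(ii) and stationarity, their brackets at time $t$ converge in $L^1$ to $2t\mathcal I/m_*^2$. The expected sum of the fourth powers of their jumps is $O(N^{-3})$. By the martingale central limit theorem \cite[Theorem 7.1.4]{EK}, each converges to a Brownian motion. Using Lemma \ref{lem:obs}(i), we obtain a coupling in which, on $[0,T]$,
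\[
u_t(\varphi)-u_0(\varphi)=\tfrac12(W_t+\hat W_t),
\]
where $W$ and $\hat W$ each have the law of a Brownian motion of variance $2\mathcal I/m_*^2$.

Summing squared increments along fine partitions, and using convexity, we get $\langle\cM(\varphi)\rangle_t\le2t\mathcal I/m_*^2$ almost surely. By Lemma \ref{lem:obs}(iii), $\langle\cM(\varphi)\rangle_t\le2\kappa t|\varphi|_{1/2}^2$. Since this upper bound is also the mean, it is an equality. By L\'evy's theorem, the $\cM(\varphi)$ are jointly Brownian, independent of $u_0$, and have the covariance of the noise in \eqref{eq:SPDE}. By variation of constants, the family $(u_t(\varphi))$, indexed by $t\ge0$ and by $\varphi$ of mean zero, has the same law as for the solution of \eqref{eq:SPDE}.

\smallskip\noindent\emph{The constant mode.}
If $\int\varphi=1$, then \eqref{eq:zero} gives, in $L^2$,
\[
u_t(\varphi)=\lim_{K\to\infty}\big(u_t(\varphi-\varphi_K)+u_0(\varphi_K)\big).
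\]
The solution of \eqref{eq:SPDE} satisfies the same identity, by a Fourier computation. As $u_0(0)=0$, the right side is determined by test functions of mean zero. This identifies the law of $u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The process $(u_t(0))_{t\ge0}$ is Gaussian with stationary increments, and
\[
\mathbb E[u_t(0)^2]=\frac\chi\pi\int_\R\frac{1-e^{-t\kappa|\zeta|^3/\chi}}{\zeta^2}\,d\zeta=\frac2\pi\,\Gamma(2/3)\,\chi^{2/3}(\kappa t)^{1/3}.
\]
Convergence of second moments, along all real times, follows from Theorem \ref{thm:main} and \eqref{eq:Holder}.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:DLR}}\label{app:DLR}

Translation invariance follows from the construction. Consider two strings of pieces with the same total length and the same total rise. Their probabilities are in the ratio of their weights $\prod\mathsf w$. A finite modification of a decorated interface takes place between two breaks, so its Radon--Nikodym derivative is the corresponding ratio of the formal weights
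\[
e^{-2\beta|\gamma|-c_\beta|V(\gamma)|}\prod_\sC\phi(\sC,\gamma).
\]
In particular, adding one decoration multiplies the weight by $\phi(\sC,\gamma)$, whatever the other decorations. Given $\gamma$, the decorations are thus independent, with probabilities $\phi/(1+\phi)$.

Let $\gamma'$ be a finite modification of $\gamma$. Compare the two interfaces on the event that no decoration contains a vertex of $V(\gamma)\triangle V(\gamma')$. The terms containing $|\Xi|$ cancel those containing $c_\beta$. For the marginal law of the interface, we are left with the ratio
\[
e^{-2\beta(|\gamma'|-|\gamma|)}\exp\Big(-\sum_\sC\Xi(\sC)\big(1\{\sC\text{ meets }\gamma'\}-1\{\sC\text{ meets }\gamma\}\big)\Big).
\]

Now fix a site $v$, and let $D$ be the set of the four dual vertices around it. Let $\cB_D$ be the family of bubbles that meet $D$, and put $\hat V:=V(\gamma)\cup V(\cB_D)\cup D$. By the cluster expansion, the conditional probability of $\cB_D$ given $\gamma$ is
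\[
e^{-2\beta|\cB_D|}\exp\Big(-\sum_\sC\Xi(\sC)\big(1\{\sC\text{ meets }\hat V\}-1\{\sC\text{ meets }\gamma\}\big)\Big).
\]
Given both, the other bubbles have law $P_{\hat V}$. Reversing $\sigma_v$ leaves $\hat V$ and the other bubbles unchanged. By parity, the two ends of $\gamma$ remain connected, so the new infinite component is a finite modification of $\gamma$. Multiplying the two displayed factors, all the terms containing $\Xi$ cancel in the ratio. What remains is $e^{-2\beta(|\omega(\sigma^v)|-|\omega(\sigma)|)}$, as required. \qed

\section{Proof of Lemma \ref{lem:move}}\label{app:move}

Let $z,z'$ be the vertices of odd degree. If there are none, let $z=z'$ be the lexicographically first vertex of $A\cup A'$. We transform $A$ by adding plaquettes modulo two. Sweep the rows above that of $z$ from top to bottom, and each row from left to right. Whenever the current set contains the horizontal edge being visited, add the plaquette below that edge. Then treat the rows below $z$ symmetrically.

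The number of horizontal edges never increases. Once the horizontal edges at a vertex have been swept, parity determines the vertical edge that leads from it towards the row of $z$. A completely swept layer of vertical edges therefore contains one edge if it separates $z$ from $z'$, and none otherwise. This is no more than $A$ had in that layer. A partly swept layer contains at most two edges more than $A$ had. Hence all the intermediate sets have at most $|A|+2$ edges.

The procedure ends at the unique set with odd vertices $z,z'$ whose horizontal edges lie in the row of $z$. It takes at most $|m|^2$ steps. Do the same for $A'$ and reverse the order. We obtain sets $A=A_0,\dots,A_{n_m}=A'$ with $|A_j|\le\max(|A|,|A'|)+2$, where $A_{j-1}$ and $A_j$ differ by the plaquette around a site $v_j$.

If $m$ applies to $\sigma$, let $\sigma^{(j)}$ be obtained by reversing $v_1,\dots,v_j$ in turn. Its contours are $(\omega\setminus A)\triangle A_j$. Their length exceeds the larger of the lengths for $\sigma$ and $T_m\sigma$ by at most two, where lengths are compared locally. Let $s_j:=\sigma^{(j)}_{v_j}$. Let $\cR_{m,j}q$ be the density of the image of $q\,d\sP$ under the map which sends $\sigma$ to $\sigma^{(j)}$ with the spin at $v_j$ set to $-1$.

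This map takes the value $\sigma^{(j-1)}$ or $\sigma^{(j)}$, so it is at most two-to-one, and each of its branches reverses a fixed finite set of spins. By the DLR equations and the bound on lengths, each branch contributes at most $e^{4\beta}$ to $\cR_{m,j}\bar q_m$. This proves (i). Parts (ii) and (iii) follow from the identity
\[
G(T_m\sigma)-G(\sigma)=\sum_js_j\,\D_{v_j}G(\sigma^{(j)}),
\]
since $\D_{v_j}G$ does not depend on the spin at $v_j$. \qed

\end{document}
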